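\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\Q{\mathcal{Q}}
\def\err{\mathcal{E}}
\def\eps{\varepsilon}
\def\Sym{\operatorname{Sym}}

\begin{document}

\title[Long progressions with restricted differences]{Logarithmic bounds for long progressions with restricted differences in $\mathbb{F}_p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq k\geq 3$ with $p$ prime. Suppose that $A\subseteq\mathbb{F}_p^n$ contains no $k$-term arithmetic progression whose common difference is a non-zero element of $\{0,1,\dots,k-1\}^n$.

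For $k=3$, Bhangale, Khot and Minzer showed that $A$ has density $O((\log\log\log n)^{-c})$. For $k\geq4$ the available bounds come from the density Hales--Jewett theorem. We prove that
\[ |A|\ll p^n(\log n)^{-c\log\log\log n} \]
for every $k$, and that
\[ |A|\ll p^ne^{-c\sqrt{\log n}} \]
for $k=4$. The first bound also holds for arbitrary polynomial progressions, provided that the prime and the set of permitted digits are large enough in terms of the polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $F=\mathbb{F}_p$, let $3\leq k\leq p$, and let $S\subseteq F$ be a set of digits containing $0$. Write $r_k^S(F^n)$ for the size of the largest subset of $F^n$ with no progression $x,x+d,\dots,x+(k-1)d$ in which $d\in S^n\setminus\{0\}$. Unless $S=F$, only an exponentially small proportion of the possible differences is allowed. Nonetheless, the density Hales--Jewett theorem of Furstenberg and Katznelson \cite{fk} gives $r_k^S(F^n)=o(p^n)$ whenever $|S|\geq2$.

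Such progressions were studied by H\k{a}z\l a, Holenstein and Mossel \cite{hhm}, and Green \cite{green} asked for effective bounds when $k=3$. The first bound with only a fixed number of logarithms was
\begin{equation}\label{bkm-bound}
r_3^{\{0,1,2\}}(F^n)\ll p^n(\log\log\log n)^{-c},
\end{equation}
due to Bhangale, Khot and Minzer \cite{bkm}. Together with Liu \cite{bklm}, they later obtained the same bound for $S=\{0,1\}$. Conlon, Fox and Pham \cite{cfp} treated three-term progressions with large digit sets by the polynomial method.

For $k\geq4$ and a small digit set such as $\{0,\dots,k-1\}$, the only general bounds of which we are aware come from quantitative forms of the density Hales--Jewett theorem. These are of Ackermann type in \cite{polymath} and primitive recursive in \cite{shelah}. Burgin, Fragkos, Kruzel, Lacey and Stokolosa \cite{bfkls} recently obtained a bound with $k^{O(k)}$ iterated logarithms for the coordinatewise pattern $x,x+y,\dots,x+y^{k-1}$. Their proof depends on the absence of abelian embeddings, and so does not apply to arithmetic progressions.

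We extend \eqref{bkm-bound} to all lengths, with a stronger bound. By an \emph{$s$-cube} we mean a sumset $T_1+\dots+T_s$ of two-element subsets of $F$. The sums need not be distinct, so $\{0,1,\dots,s\}$ is an $s$-cube.

\begin{theorem}\label{main}
Let $p\geq k\geq3$, and suppose that $S$ contains $0$ and a $(k-1)$-cube. Then for $n\geq16$ we have
\[ r_k^S(F^n)\ll_p p^n(\log n)^{-c\log\log\log n}, \]
where $c=c(p)>0$.
\end{theorem}

\begin{theorem}\label{four}
Let $p\geq5$, and suppose that $S$ contains $0$ and a $3$-cube. Then
\[ r_4^S(F^n)\ll_p p^ne^{-c\sqrt{\log n}}, \]
where $c=c(p)>0$.
\end{theorem}

\begin{theorem}\label{poly}
Let $k\geq2$, and let $P_1,\dots,P_k\in\Z[y]$ be distinct and vanish at $0$. There are $M,p_0$ with the following property. Let $p\geq p_0$ and $n\geq16$, and let $S\subseteq F$ contain $0$ and $M+1$ consecutive residues. Suppose that $A\subseteq F^n$ contains no $k$ distinct points $x+P_1(y),\dots,x+P_k(y)$ with $y\in S^n$, the polynomials being evaluated coordinatewise. Then
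\[ |A|\ll p^n(\log n)^{-c\log\log\log n}, \]
with constants depending only on $p$ and the polynomials.
\end{theorem}

\noindent\textit{Remarks.} By Szemer\'edi's cube lemma, Theorem \ref{main} applies to every $S\ni0$ with $|S|\geq C_kp^{1-2^{2-k}}$. It does not apply to $S=\{0,1\}$, and we prove nothing about that case. Unlike \cite{bfkls}, we do not give explicit values for $M$ and $p_0$.

The proofs use a density increment argument in which the density grows by a constant factor at each step. This device is due to Heath-Brown \cite{hb} and Szemer\'edi \cite{sz}. We use it in the form given by Green and Tao \cite{gt}, who collect many phases by an energy increment and then linearize them together using the Chevalley--Warning theorem; see also \cite{lss}. The phases come from the inverse theorems of Mili\'cevi\'c \cite{mil} and Prendiville \cite{pren}. Random restrictions and the merging of coordinates into blocks are familiar from \cite{bkm,bklm,polymath}.

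The main obstacle is the following. Restricted progressions are controlled by a Gowers norm in the directions of a \emph{random} set $J$ of coordinates. An energy increment gives, for each $J$, a structured approximation $g_J$ to $1_A$, but the count has to be compared with that of a single function. We show in Lemma \ref{averaging} that the average of the $g_J$ will serve, provided that it is taken over polynomially sparser sets $J$ than those which control the count.

Theorems \ref{main} and \ref{poly} are proved in \S\S\ref{block-sec}--\ref{inc-sec}. Each step of that argument replaces the dimension by a small power of itself. In \S\S\ref{quad-sec}--\ref{mix-sec} we avoid this loss for $k=4$ by remaining on an intersection of quadrics, as Prendiville \cite{pren} does for unrestricted differences.

\section{General notation}

The prime $p$ is odd and fixed. The positive constants $c,C$, and all implied constants, may depend on $p$ and on the configuration being counted. We put $e_p(t):=e^{2\pi it/p}$ and $[n]:=\{1,\dots,n\}$. Products of vectors are taken coordinatewise.

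Functions $f,g$ on $F^n$ are real-valued, and are \emph{$1$-bounded} if they take values in $[-1,1]$. Inner products and $L^2$ norms refer to the uniform probability measure. We write $\Delta_hf(x):=f(x)f(x+h)$. For a probability measure $\sigma$ on $F^n$ we put $\widehat\sigma(\xi):=\E_{h\sim\sigma}e_p(\xi\cdot h)$.

If $J\subseteq[n]$, then $F^J$ is the space of vectors supported in $J$. A \emph{random subset of rate $\rho$} contains each element independently with probability $\rho$. For subsets of $[n]$ we write $J\sim\rho$. By Chernoff's inequality, $|J|<\rho n/2$ with probability at most $e^{-\rho n/8}$.

\section{Block geometry}\label{block-sec}

\begin{definition}[Patterns]
A \emph{pattern} consists of a set $S\subseteq F$ containing $0$ and distinct maps $P_1,\dots,P_k:S\to F$ vanishing at $0$, where $k\geq2$. A vector $y\in S^n$ is \emph{full} if every element of $S$ occurs among its coordinates. A \emph{copy} of the pattern is a tuple $(x+P_i(y))_{i\leq k}$ with $x\in F^n$ and $y$ full.
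\end{definition}

The points of a copy are distinct. Let $N(\delta)$ be the least $N\geq1$ such that, for all $n\geq N$, every subset of $F^n$ of density at least $\delta$ contains a copy. For the moment we allow the value $\infty$. Vacuously $N(\delta)=1$ for $\delta>1$. Fixing a full $y$ and choosing $x$ at random shows that
\begin{equation}\label{base}
N(1-1/2k)\leq|S|.
\end{equation}

\begin{definition}[Block subspaces]
A \emph{block subspace} of dimension $m$ is the image of a map $F^m\to F^n$ of the form $t\mapsto z+t_1w_1+\dots+t_mw_m$, where the $w_i$ are non-zero vectors in $\{0,1\}^n$ with disjoint supports. We identify it with $F^m$ by this map.
\end{definition}

The identification takes copies to copies, and restricted progressions to restricted progressions. Cosets of $F^J$ are block subspaces, and so is a block subspace of a block subspace.

\begin{lemma}[Zero-one solutions]\label{cw}
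Suppose that some polynomials on $F^I$ vanish at $0$, and that their degrees sum to less than $|I|/(p-1)$. Then they have a common zero in $\{0,1\}^I\setminus\{0\}$.
\end{lemma}

\begin{proof}
Replace each variable by its $(p-1)$st power and apply the Chevalley--Warning theorem.
\end{proof}

\begin{lemma}[Simultaneous linearization]\label{linearize}
Let $Q_1,\dots,Q_K$ be polynomials of degree at most $d$ on $F^n$, where $n\geq(2Km)^{C_d}$ and $K,m\geq1$. Then $F^n$ can be partitioned into $m$-dimensional block subspaces on each of which all the $Q_i$ are constant.
\end{lemma}

\begin{proof}
We induct on $d$, the case $d=0$ being trivial. Put $m':=\lceil(2Km)^{C_{d-1}}\rceil$, and choose disjoint sets $I_1,\dots,I_{m'}$, each consisting of $pdK(m')^d$ coordinates. Let $H_i$ be the homogeneous part of $Q_i$ of degree $d$. We successively find non-zero $w_j\in\{0,1\}^{I_j}$ such that every $H_i(t_1w_1+\dots+t_jw_j)$ is the zero polynomial in $t$.

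Given $w_1,\dots,w_{j-1}$, this requires the vanishing of the coefficients of the monomials which involve $t_j$. These are at most $K(m')^d$ polynomials in $w_j$, of degree at most $d$ and without constant term, so Lemma \ref{cw} supplies $w_j$. On each coset of the span of $w_1,\dots,w_{m'}$ the $Q_i$ have degree at most $d-1$, and the inductive hypothesis applies.
\end{proof}

\section{The form $\Lambda$ and the restricted Gowers norms}\label{lambda-sec}

Given a pattern and a probability measure $\pi$ on $S$, put
\[ \Lambda_\pi(f_1,\dots,f_k):=\E_{x\in F^n}\E_{y\sim\pi^n}\prod_{i=1}^kf_i(x+P_i(y)), \]
and abbreviate $\Lambda_\pi(f,\dots,f)$ to $\Lambda_\pi(f)$. Define
\[ \|f\|_{U^s(J)}^{2^s}:=\E_{x\in F^n}\E_{h_1,\dots,h_s\in F^J}\Delta_{h_1}\cdots\Delta_{h_s}f(x),\qquad
\|f\|_{s,\eps}^{2^s}:=\E_{J\sim\eps}\|f\|_{U^s(J)}^{2^s}. \]
The first quantity is the average, over the cosets $W$ of $F^J$, of the $2^s$th power of the usual Gowers norm $\|f\|_{U^s(W)}$. In particular $\|f\|_{s,\eps}$ is non-decreasing in $s$.

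\begin{definition}[Control]
A pattern is \emph{$s$-controlled} if there are a probability measure $\mu$ on $S$ and constants $0<\eps,c_0<1$ such that
\[ |\Lambda_\mu(f_1,\dots,f_k)|\leq\min_i\|f_i\|_{s,\eps}^{c_0} \]
for all $n$ and all $1$-bounded $f_1,\dots,f_k$.
\end{definition}

\begin{proposition}[Generalized von Neumann]\label{gvn}
In Theorem \ref{main}, the pattern $0,y,\dots,(k-1)y$ is $(k-1)$-controlled. In Theorem \ref{poly}, if $M$ and $p_0$ are large enough, then $P_1,\dots,P_k$ define a pattern which is $s$-controlled for some $2\leq s\leq p$.
\end{proposition}

Our density increment step is most conveniently stated as a recursion.

\begin{theorem}[Density increment]\label{dens-inc}
Consider an $s$-controlled pattern with $2\leq s\leq p$. Let $0<\beta<\alpha<1$ and $0<\delta\leq1$, suppose that $m:=N(\beta)$ is finite, and put $\tau:=(\alpha-\beta)p^{-2m}\delta^k$. Then
\[ \log N(\delta)\leq C\log N(\delta/\alpha)+\log^C(2/\tau). \]
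\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{poly} assuming these two results]
Put $L:=\log(2/\delta)$. We apply the recursion $1+\lfloor L/\log(1/\alpha)\rfloor$ times, or until the density exceeds $1$. This gives
\begin{equation}\label{iterated}
\log\log N(\delta)\ll\frac{L}{\log(1/\alpha)}+\log\Big(m+L+\log\frac1{\alpha-\beta}\Big).
\end{equation}
First take $\beta=1-1/2k$ and $\alpha=1-1/4k$. By \eqref{base} we obtain $\log\log N(\delta)\leq C_1\log(2/\delta)$ for all $\delta\leq 1$.

Now let $L$ be large, and take $\beta=2L^{-1/2C_1}$ and $\alpha=2\beta$. The bound just proved gives $\log m\leq L^{1/2}$, and so \eqref{iterated} improves to
\[ \log\log N(\delta)\ll L/\log L. \]
A set $A\subseteq F^n$ as in either theorem contains no copy, so its density $\delta$ satisfies $n<N(\delta)$. For large $n$ this forces $L\gg\log\log n\cdot\log\log\log n$.
\end{proof}

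The rest of this section concerns control. We begin with a positivity property.

\begin{lemma}[Comparison]\label{compare}
Let $h_1,\dots,h_s$ be independent random vectors whose laws have real Fourier transforms.
\begin{enumerate}
\item[(i)] The quantity $\E_h\E_x\Delta_{h_1}\cdots\Delta_{h_s}f(x)$ does not decrease if the law of some $h_l$ is replaced by one with a pointwise larger Fourier transform. In particular $\|f\|_{U^s(J)}$ is non-increasing in $J$, and $\|f\|_{s,\eps}$ is non-increasing in $\eps$.
\item[(ii)] Suppose that $h_l=c_l(u_l-u_l')$, where the $u_l,u_l'$ are independent and uniform on $\{0,1\}^n$, and the vectors $c_l\in F^n$ have no zero coordinates in $I$. Then
\[ \E_h\E_x\Delta_{h_1}\cdots\Delta_{h_s}f(x)\leq\E_J\|f\|_{U^s(J)}^{2^s}, \]
where $J$ is a random subset of $I$ of rate $\eps_s:=\sin^{2s}(\pi/p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), fix the other shifts and use the identity
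\[ \E_{h\sim\sigma}\E_xG(x)G(x+h)=\sum_\xi|\widehat G(\xi)|^2\widehat\sigma(\xi). \]
In (ii), the law of $h_l$ has Fourier transform
\[ \prod_j\cos^2(\pi c_l(j)\xi_j/p)\leq\cos^2(\pi/p)^{\#\{j\in I:\xi_j\neq0\}}. \]
The right-hand side is the transform of a uniform element of $F^{J_l}$, where $J_l$ is a random subset of $I$ of rate $\sin^2(\pi/p)$. Make this replacement for each $l$. Then condition on the $J_l$, and use (i) again to replace each of them by $J:=\bigcap_lJ_l$.
\end{proof}

\begin{lemma}[The linear case]\label{linear}
Let $\lambda_0,\dots,\lambda_s\in F^n$, and let $I$ be the set of coordinates at which $\lambda_0$ differs from all of $\lambda_1,\dots,\lambda_s$. Let $d=a_1+\dots+a_s$, where the $a_l$ are independent and uniform on $T_l^n$, and $|T_l|=2$. Then for $1$-bounded $f_0,\dots,f_s$ we have
\[ \Big|\E_{x,d}\prod_{l=0}^sf_l(x+\lambda_ld)\Big|^{2^s}\leq\E_J\|f_0\|_{U^s(J)}^{2^s}, \]
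where $J$ is a random subset of $I$ of rate $\eps_s$.
\end{lemma}

\begin{proof}
Replace $x$ by $x-\sum_{l\geq1}\lambda_la_l$. For $l\geq1$, the argument of $f_l$ no longer involves $a_l$. Apply Cauchy--Schwarz $s$ times, replacing each $a_l$ by two copies $a_l^0,a_l^1$. This bounds the left-hand side by $\E\Delta_{h_1}\cdots\Delta_{h_s}f_0$ with $h_l=(\lambda_0-\lambda_l)(a_l^1-a_l^0)$. Now use Lemma \ref{compare}(ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{gvn}]
The first assertion is Lemma \ref{linear}, with constant vectors $\lambda_l$ and $I=[n]$. For the second we use Bergelson's PET induction \cite{berg}.

Fix $i$. By a \emph{family} we mean a finite set $\Q$ of polynomials in $y$, without constant term, whose coefficients are integer polynomials in some parameters. We require it to contain $0$ and a distinguished non-zero member $Q_*$ of maximal degree. We begin with $\{P_j-P_{j_0}:j\leq k\}$ and $Q_*=P_i-P_{j_0}$, where $j_0$ maximizes the degree of the latter.

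If $\deg Q_*\geq2$, introduce new parameters $u,u'$ and form the polynomials
\[ Q(y+u)-Q(u),\qquad Q(y+u')-Q(u')\qquad(0\neq Q\in\Q). \]
The polynomial $Q_*':=Q_*(y+u)-Q_*(u)$ occurs only once in this list, since it involves $u$ and specializes to $Q_*$ at $u=0$. Among the other members of least degree, choose $Q_0$ to maximize $\deg(Q_*'-Q_0)$. Subtracting $Q_0$ from the whole list gives a new family, in which $Q_*'-Q_0$ has maximal degree. The number of distinct leading coefficients is unchanged in each degree above $\deg Q_0$, and falls by one in degree $\deg Q_0$. The process therefore stops, after $r_i$ steps say, at a family $\{\lambda_0y,\dots,\lambda_{s_i}y\}$ with distinguished member $\lambda_0y$.

Choose $r\geq\max_ir_i$ and $s\geq\max(2,\max_is_i)$. Choose $H$ exceeding the total degree of the non-zero polynomial $\Pi_i:=\prod_{l\geq1}(\lambda_0-\lambda_l)$ for every $i$. Let $M\geq rH+s$ exceed the degrees of the $P_j$, and suppose that $b,\dots,b+M\in S$. For large $p$ the $P_j$ are distinct on $S$. Define $\mu$ by letting $\mu^n$ be the law of
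\[ y=b\mathbf{1}+u_1+\dots+u_r+a_1+\dots+a_s, \]
where the $u_l$ are uniform on $\{0,\dots,H\}^n$, the $a_l$ are uniform on $\{0,1\}^n$, and all are independent.

Consider an average of $\prod_{Q\in\Q}f_Q(x+Q(y))$ over $x$, $y$ and the parameters. Here the $f_Q$ are $1$-bounded and may depend on the parameters, and $f_{Q_*}$ is a translate of $f_i$. Apply Cauchy--Schwarz to remove the factor with $Q=0$, duplicating the next summand $u_l$ of $y$. Regard its two copies as parameters and the remaining sum as the new $y$. After translating $x$, this bounds the square of the average by an average of the same kind for the next family.

After $r_i$ steps we freeze the unused summands and apply Lemma \ref{linear}. The set $I$ consists of the coordinates at which $\Pi_i$ does not vanish modulo $p$. For large $p$ it is a random set of some rate $\gamma_i>0$, by the choice of $H$. Thus $|\Lambda_\mu(f_1,\dots,f_k)|^{2^{r_i}}\leq\|f_i\|_{s_i,\gamma_i\eps_{s_i}}$. Monotonicity in both indices completes the proof.
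\end{proof}

Control survives when $\mu$ is diluted, and only the rate is affected.

\begin{lemma}[Dilution]\label{dilute}
For an $s$-controlled pattern, let $\pi$ be a probability measure on $S$ which gives every element mass at least $1/m$. Then for $1$-bounded functions we have
\[ |\Lambda_\pi(f_1,\dots,f_k)|\leq\min_i\|f_i\|_{s,\eps/m}^{c_0}. \]
\end{lemma}

\begin{proof}
Since $\pi\geq\mu/m$, we may sample $y$ by choosing $I\sim1/m$, and then using $\mu$ on $I$ and another measure off $I$. Condition on $I$ and on the coordinates of $x,y$ outside $I$, and apply the definition of control in $F^I$. The coset of $F^I$ on which $f_i$ is evaluated is uniformly distributed. The claim follows on averaging, by the concavity of $t\mapsto t^{c_0/2^s}$.
\end{proof}

\section{Inverse theorems, and an averaged Koopman--von Neumann theorem}

We quote two inverse theorems. In both, $W$ is a finite vector space over $F$ and $0<\eta\leq1/2$.

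\begin{theorem}[Inverse theorem for $U^s$, {\cite[Theorem 2]{mil}}]\label{inv}
Let $2\leq s\leq p$, and let $f$ be $1$-bounded with $\|f\|_{U^s(W)}\geq\eta$. Then there is a polynomial $q$ of degree less than $s$ such that
\[ |\E_{x\in W}f(x)e_p(q(x))|\geq\exp(-\log^{O(1)}(2/\eta)). \]
\end{theorem}

\begin{theorem}[Relative inverse theorem for $U^3$, {\cite[Theorem 1.2]{pren}}]\label{rel-inv}
Let $Z\subseteq W$ be the common zero set of $K$ quadratic polynomials. Suppose that the quadratic part of every non-trivial linear combination of them has rank at least $C(K+\log(2/\eta))$. If $|f|\leq1_Z$ and $\|f\|_{U^3(W)}\geq\eta\|1_Z\|_{U^3(W)}$, then there is a polynomial $q$ of degree at most $2$ such that
\[ |\E_{x\in Z}f(x)e_p(q(x))|\geq\eta^{O(1)}. \]
\end{theorem}

The case $K=0$ of the latter is due to Gowers, Green, Manners and Tao \cite{ggmt}. Both theorems enter through the usual energy increment argument (cf.\ \cite[\S6]{gt}).

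\begin{lemma}[Koopman--von Neumann]\label{kvn}
Let $A\subseteq Z\subseteq W$ with $Z$ non-empty. Suppose that whenever $|f|\leq1_Z$ and $\|f\|_{U^s(W)}\geq\eta\|1_Z\|_{U^s(W)}$, some polynomial $q$ of degree less than $s$ satisfies $|\E_{x\in Z}f(x)e_p(q(x))|\geq\kappa$. Then there are at most $\kappa^{-2}$ such polynomials for which
\[ \|1_A-g\|_{U^s(W)}\leq\eta\|1_Z\|_{U^s(W)}. \]
Here $g$ vanishes off $Z$, and on each joint level set of the polynomials in $Z$ it equals the density of $A$ in that set.
\end{lemma}

\begin{proof}
Start with no polynomials. While the conclusion fails, apply the hypothesis to $1_A-g$ and adjoin $q$. By Pythagoras' theorem, each step increases $\E_{x\in Z}g(x)^2\in[0,1]$ by at least $\kappa^2$.
\end{proof}

We shall apply this on each coset of each $F^J$, obtaining an error $f_J$ which is uniform along $J$. The next lemma combines these errors. It uses the dual functions
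\[ \D_If(x):=\E_{h_1,\dots,h_s\in F^I}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}f(x+\omega\cdot h). \]
We have $\langle f,\D_If\rangle=\|f\|_{U^s(I)}^{2^s}$, and the Gowers--Cauchy--Schwarz inequality gives $|\langle g,\D_If\rangle|\leq\|g\|_{U^s(I)}\|f\|_{U^s(I)}^{2^s-1}$.

\begin{lemma}[Averaging over restrictions]\label{averaging}
Let $0<\rho<\eps<1$ and $Z\subseteq F^n$. For each $J\subseteq[n]$ let $f_J$ satisfy $|f_J|\leq1_Z$, and put $f:=\E_{J\sim\rho}f_J$. Then
\begin{align*}
\|f\|_{s,\eps}^{2^s}\leq{}&\big(\E_{J\sim\rho}\|f_J\|_{U^s(J)}^{2^s}\big)^{1/2^s}\|1_Z\|_{s,\eps}^{2^s-1}\\
&+(\rho/\eps)^{1/2}\|1_Z\|_2\big(\E_{I\sim\eps}\|1_Z\D_I1_Z\|_2^2\big)^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
Choose $I\sim\eps$, and let $J$ be a random subset of $I$ of rate $\rho/\eps$. For every real function $G$ of $I$ we have the standard maximal correlation inequality
\begin{equation}\label{maxcor}
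\E_J|\E(G\mid J)-\E G|^2\leq(\rho/\eps)\E G^2.
\end{equation}
To see this, expand $G$ in the orthonormal basis
\[ \chi_T:=\prod_{j\in T}\frac{1_{j\in I}-\eps}{\sqrt{\eps(1-\eps)}}. \]
The functions $\E(\chi_T\mid J)$ are orthogonal. They have squared norms $\theta^{|T|}$, where $\theta=\frac{\rho(1-\eps)}{\eps(1-\rho)}\leq\rho/\eps$.

Put $\D:=\E_I\D_If$. This function does not depend on $J$, and so
\[ \|f\|_{s,\eps}^{2^s}=\E_J\langle f_J,\D\rangle=\E_{I,J}\langle f_J,\D_If\rangle+\E_J\langle f_J,\D-\E(\D_If\mid J)\rangle. \]
Since $J\subseteq I$, Lemma \ref{compare}(i) shows that
\[ |\langle f_J,\D_If\rangle|\leq\|f_J\|_{U^s(J)}\|1_Z\|_{U^s(I)}^{2^s-1}. \]
H\"older's inequality now bounds the first term. For the second, use Cauchy--Schwarz and apply \eqref{maxcor} to $G=\D_If(x)$ for each $x\in Z$, noting that $|\D_If|\leq\D_I1_Z$.
\end{proof}

\section{The density increment}\label{inc-sec}

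We need a version of Varnavides' averaging argument \cite{var} which produces a product measure.

\begin{lemma}[Supersaturation]\label{supersat}
Let $m=N(\beta)$ be finite, and let $g:F^n\to[0,1]$ have mean $\alpha>\beta$. Then $\Lambda_\pi(g)\geq(\alpha-\beta)p^{-2m}$ for some probability measure $\pi$ on $S$ which gives every element mass at least $1/m$.
\end{lemma}

\begin{proof}
Given $h:F^m\to[0,1]$, include each point $t$ in a random set independently with probability $h(t)$. This set has density at least $\beta$ with probability at least $\E h-\beta$. Counting its copies, we obtain
\[ \sum_{t\in F^m}\sum_{y\text{ full}}\prod_ih(t+P_i(y))\geq\E h-\beta. \]
Apply this to $h(t):=g(x+(t_{b(1)},\dots,t_{b(n)}))$, and average over all $x\in F^n$ and all maps $b:[n]\to[m]$. The right-hand side becomes $\alpha-\beta$. The term $(t,y)$ becomes $\Lambda_\pi(g)$, where $\pi$ is the distribution of a random coordinate of $y$. There are at most $p^{2m}$ terms.
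\end{proof}

\begin{proof}[Proof of Theorem \ref{dens-inc}]
We may suppose that $N':=N(\delta/\alpha)$ is finite. Choose $\eta=(\tau/2)^{O(1)}$ so that $k(3\eta)^{c_0/2^s}\leq\tau/2$, and put $\rho:=\eta^2\eps/m$. Let $1\leq K\leq\exp(\log^{O(1)}(2/\tau))$ bound the number of polynomials given by Theorem \ref{inv} and Lemma \ref{kvn} with $Z=W$. Since $m\leq1/\tau$, it suffices to find a copy in every set $A\subseteq F^n$ of density $\sigma\geq\delta$ when
\[ n\geq(2KN'/\rho\eta)^{C'} \]
and $C'$ is large. Suppose that $A$ has no copy.

If $|J|\geq\rho n/2$, apply Lemma \ref{kvn} on every coset of $F^J$. This gives a function $g_J$ of mean $\sigma$ with $\|1_A-g_J\|_{U^s(J)}\leq\eta$. We must have $g_J\leq\sigma/\alpha$ everywhere. Indeed, Lemma \ref{linearize} partitions each joint level set into block subspaces of dimension $N'$, and $A$ has density less than $\delta/\alpha$ on every one of them.

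The remaining $J$ have probability at most $\eta^{2^s}$ when $J\sim\rho$. For these, put $g_J:=\sigma$. Then $g:=\E_{J\sim\rho}g_J$ has mean $\sigma$, and $0\leq g\leq\min(1,\sigma/\alpha)$. Lemma \ref{averaging}, with $Z=F^n$ and $f_J=1_A-g_J$, gives
\[ \|1_A-g\|_{s,\eps/m}^{2^s}\leq3\eta. \]
Applying Lemma \ref{supersat} to $\alpha g/\sigma$, we find $\pi$ with $\Lambda_\pi(g)\geq\tau$. By Lemma \ref{dilute} and telescoping,
\[ \Lambda_\pi(1_A)\geq\tau-k(3\eta)^{c_0/2^s}\geq\tau/2. \]
But only vectors $y$ which are not full can contribute to $\Lambda_\pi(1_A)$, and these have probability at most $pe^{-n/m}<\tau/2$. This is a contradiction.
\end{proof}

\section{Quadratic geometry on block subspaces}\label{quad-sec}

For the rest of the paper $p\geq5$, and $S$ contains $0$ and a $3$-cube $T_1+T_2+T_3$. A set is \emph{progression-free} if it has no four-term progression with difference in $S^n\setminus\{0\}$. Ordinary rank is not suitable here: the form $\sum_jx_j^2$ has full rank but agrees with a linear form on $\{0,1\}^n$.

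\begin{definition}[Split rank]
A symmetric bilinear form on $F^n$ has \emph{split rank} at least $R$ if its matrix has a submatrix of rank at least $R$ whose rows and columns are indexed by disjoint sets. A tuple of $K\geq0$ quadratic polynomials is \emph{$R$-regular} if the quadratic part of every non-trivial linear combination has split rank at least $R$. We then call its common zero set a \emph{$(K,R)$-variety}.
\end{definition}

In particular $F^n$ is a $(0,R)$-variety for every $R$. The following result is proved in the next section.

\begin{theorem}[Relative density increment]\label{rel-inc}
Let $0<\delta\leq1$ and $D:=\lceil(2/\delta)^C\rceil$. Let $Z\subseteq F^n$ be a $(K,R)$-variety with $n\geq R\geq D(K+1)$, and let $A\subseteq Z$ be progression-free with relative density $\sigma\geq\delta$. Then there are a coset $W$ of some $F^J$ with $|J|\geq n/D$, and at most $K+D$ polynomials of degree at most $2$ on $W$, whose common zero set is non-empty and contains $A$ with relative density at least $8\sigma/7$.
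\end{theorem}

In order to iterate this we must restore regularity, losing only a polynomial factor in the dimension.

\begin{lemma}[Rank lemma for blocks]\label{rank-lemma}
For all $K,R\geq1$ there is an integer $\ell=\ell(K,R)\leq(2KR)^{O(1)}$ with the following property. Let $n\geq\ell^2$, let $B_1,\dots,B_K$ be symmetric bilinear forms on $F^n$, and let $H_0$ be a linear subspace of codimension at most $K$. Then $H_0$ contains a linear block subspace of dimension at least $n/2\ell$ on which each $B_\lambda:=\sum_i\lambda_iB_i$ is either diagonal or of split rank at least $R$. The second alternative holds whenever $B_\lambda$ has split rank at least $\ell^2$ on $F^n$.
\end{lemma}

\begin{proof}
We may take $R$ to be an integer. Put $P:=K(K+1)R$ and $\ell:=p(K+2KP)$. We maintain a subspace $H$ and a set $T\subseteq[n]$, initially $H_0$ and $\emptyset$. Call a non-zero vector in $H\cap\{0,1\}^n$ \emph{available} if its support has size at most $\ell$ and avoids $T$. Let $\mathcal N$ be the space of $\lambda\in F^K$ such that $B_\lambda(w,w')=0$ for all disjointly supported available $w,w'$.

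To \emph{select} such a pair means to add both supports to $T$, and to intersect $H$ with the kernels of all the forms $B_i(w,\cdot)$ and $B_i(w',\cdot)$. This can only enlarge $\mathcal N$. A \emph{round} is the following procedure. As long as there is some $\lambda\notin\mathcal N$ for which $B_\lambda$ vanishes on every pair selected in the present round, select a pair on which $B_\lambda$ does not vanish. Each selection imposes a new linear condition on $\lambda$, so a round selects at most $K$ pairs.

Perform the rounds in batches of $R$. During one of the first $K+1$ batches $\mathcal N$ does not change, and we stop at the end of that batch. At most $P$ pairs have been selected. Hence $|T|\leq2P\ell\leq\ell^2/5$, and $H$ has codimension at most $\ell/p$. By Lemma \ref{cw}, any $\ell$ coordinates outside $T$ support an available vector. Take $\lfloor(n-|T|)/\ell\rfloor\geq n/2\ell$ such vectors with disjoint supports, together with the pairs selected in the last batch. These span our block subspace.

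All these vectors were available when the last batch began, so $B_\lambda$ is diagonal for $\lambda\in\mathcal N$. If $\lambda\notin\mathcal N$, then each of the last $R$ rounds contains a pair with $B_\lambda(w,w')\neq0$. Different pairs are orthogonal, so $B_\lambda$ has split rank at least $R$.

Finally, suppose that $B_\lambda$ has rank at least $\ell^2$ on $F^I\times F^{I'}$, with $I,I'$ disjoint. The available vectors supported in $I$ span a subspace of codimension less than $\ell$ in $F^{I\setminus T}$. Otherwise a complementary coordinate subspace would contain an available vector. The same holds for $I'$. On these two spans $B_\lambda$ has rank at least $\ell^2-|T|-2\ell>0$, and so $\lambda\notin\mathcal N$.
\end{proof}

\begin{corollary}[Regularization]\label{regularize}
Let $K,R\geq1$, let $n\geq(2KR)^C$, and let $Z\subseteq F^n$ be the common zero set of at most $K$ polynomials of degree at most $2$. Then $F^n$ can be partitioned into block subspaces $V$ of dimension at least $n/(2KR)^C$ such that each $Z\cap V$ is either empty or a $(K',R)$-variety in $V$ with $K'\leq K$.
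\end{corollary}

\begin{proof}
Write $Q_\lambda$ for the linear combinations of the polynomials, and $B_\lambda$ for their bilinear forms. Put $R_2:=\ell(K,R)^2$ and $R_1:=\ell(K,R_2)^2$. We apply Lemma \ref{rank-lemma} three times.

The first application, with parameter $R_1$, gives a block subspace $V_1$ on which $B_\lambda$ is diagonal for $\lambda$ in some space $\mathcal N$, and has split rank at least $R_1$ otherwise. For the second, work in $V_1$ with parameter $R_2$, and define $H_0$ by the equations $\sum_jB_\lambda(e_j,e_j)w_j=0$ for $\lambda\in\mathcal N$. On the resulting space $V_2$, the forms with $\lambda\in\mathcal N$ vanish and the others have split rank at least $R_2$.

On each coset of $V_2$ the $Q_\lambda$ with $\lambda\in\mathcal N$ are therefore affine. Apply the lemma there with parameter $R$, taking $H_0$ to be the common kernel of their linear parts, and partition into cosets of the resulting subspace. On each piece $Q_\lambda$ is constant for $\lambda\in\mathcal N$, and a basis for a complement of $\mathcal N$ gives an $R$-regular tuple.
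\end{proof}

\begin{proof}[Proof of Theorem \ref{four} assuming Theorem \ref{rel-inc}]
Let $A\subseteq F^n$ be progression-free of density $\delta$. Choose an integer $t\ll\log(2/\delta)$ with $(8/7)^t\delta>1$, and put $R:=D(tD+1)$. Start with $Z=F^n$. Apply Theorem \ref{rel-inc}, then Corollary \ref{regularize}, and pass to a piece on which the increased relative density is retained. We obtain a progression-free subset of a new $(K,R)$-variety, where $K$ has grown by at most $D$.

There is some $D'\leq(2/\delta)^{O(1)}$ such that each of the first $t$ steps is possible if the dimension is at least $D'$, and divides the dimension by at most $D'$. We cannot complete $t$ steps, so $n<(D')^t$. Thus $\log n\ll\log^2(2/\delta)$.
\end{proof}

\section{Mixing on intersections of quadrics}\label{mix-sec}

Let $Z$ be the zero set of an $R$-regular tuple $Q(x)=B(x,x)+2L(x)+Q(0)$, which takes values in $F^K$.

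\begin{lemma}[Random minors]\label{minors}
Retain each row and each column of a matrix of rank at least $R$ independently with probability $\gamma$. The resulting matrix has rank at least $\gamma^2R/4$ with probability at least $1-2e^{-\gamma^2R/16}$.
\end{lemma}

\begin{proof}
Apply Chernoff's inequality to a maximal independent set of rows, and then to a maximal independent set of columns of the matrix which remains.
\end{proof}

Call a tuple $z=(z_1,\dots,z_m)$ of random vectors in $F^n$ \emph{spanning} if the $n$ columns $(z_1(j),\dots,z_m(j))$ are independent, with a common law $\pi$ whose support lies in no proper affine subspace of $F^m$. We shall use only finitely many laws $\pi$, depending on $p$ and the $T_i$, and we allow constants to depend on them.

\begin{lemma}[Restricted Gauss sums]\label{gauss}
Let $z$ be spanning, and let $\xi_{uv}=\xi_{vu}\in F^K$ be not all zero. If $\psi(z)$ is the sum of $\sum_{u,v}\xi_{uv}\cdot B(z_u,z_v)$ and an affine function of $z$, then $|\E e_p(\psi(z))|\ll e^{-cR}$.
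\end{lemma}

\begin{proof}
Choose $u,v$ and disjoint $I,I'\subseteq[n]$ such that $\xi_{uv}\cdot B$ has rank at least $R$ on $F^I\times F^{I'}$. Fix the columns outside $I\cup I'$. The terms of $\psi$ which involve both $I$ and $I'$ make up a bilinear form $M$, and twice the matrix just chosen is a submatrix of $M$. Two applications of Cauchy--Schwarz give
\[ |\E e_p(\psi)|^4\leq\E e_p(M(w,w')). \]
Here $w,w'$ have independent columns, indexed by $I$ and $I'$, and the law of each column has Fourier transform $|\widehat\pi|^2$.

Away from zero we have $|\widehat\pi|^2\leq1-\gamma$ for some $\gamma>0$. The right-hand side therefore does not decrease if each column of $w$ is instead taken to be uniform with probability $\gamma$, and zero otherwise. We may then do the same for $w'$. The expectation becomes that of $p^{-r}$, where $r$ is the rank of $M$ on the uniform columns. Lemma \ref{minors} finishes the proof.
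\end{proof}

We use the following bookkeeping for quadratic constraints. Let $E$ be the $F$-span of formal variables, one for each vector in a spanning tuple $z=(x,a_1,a_2,\dots)$. We denote these variables by $X,A_1,A_2,\dots$. Map $E$ linearly to $F^n\times F$ by $X\mapsto(x,1)$ and $A_i\mapsto(a_i,0)$. If $v,v'\in E$ have images $(w,t),(w',t')$, define
\[ (vv')(z):=B(w,w')+tL(w')+t'L(w)+tt'Q(0), \]
and extend linearly to $\Sym^2E$. For example, $(X+A_1)^2(z)=Q(x+a_1)$. To a subspace $U\leq\Sym^2E$ we attach the weight
\[ \nu_U(z):=p^{K\dim U}\,1_{u(z)=0\text{ for all }u\in U}=\sum_{\xi\in U\otimes F^K}e_p(\xi(z)). \]
Put $\err:=p^{C(K+1)}e^{-cR}$, with $C$ large and $c$ small.

\begin{lemma}[Expectation of weights]\label{weights}
We have $|\E\nu_U-1|\leq\err$. Moreover, let $z'$ be a subtuple of $z$ containing $x$, and let $E'\leq E$ be the corresponding subspace. Suppose that $z'$, together with two conditionally independent copies of the remaining vectors, is spanning. Then
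\[ \E\,|\E(\nu_U\mid z')-\nu_{U\cap\Sym^2E'}(z')|\leq\err. \]
\end{lemma}

\begin{proof}
For the first claim, apply Lemma \ref{gauss} to each $\xi\neq0$. For the second, let $\xi$ lie outside $(U\cap\Sym^2E')\otimes F^K$, and let $\widetilde z$ be a conditionally independent copy of $z$. Then
\[ \E|\E(e_p(\xi(z))\mid z')|^2=\E e_p(\xi(z)-\xi(\widetilde z)). \]
Since $\xi$ involves a variable outside $E'$, Lemma \ref{gauss} applies to the right-hand side. Now sum over $\xi$.
\end{proof}

From now on we suppose that $\err\leq1/2$. The eight squares $(Y+\omega\cdot H)^2$, $\omega\in\{0,1\}^3$, span a seven-dimensional space $U_\square$, with basis $Y^2$, $2YH_i+H_i^2$ and $H_iH_j$ for $i<j$. Two such spaces with the same $Y$ and independent $H$ have a sum of dimension $13$. Taking $s=3$ and $\eps:=\eps_3$, we deduce from Lemma \ref{weights} that
\begin{equation}\label{cubes}
|p^K\E1_Z-1|\leq\err,\qquad\|1_Z\|_{3,\eps}^8\ll p^{-7K},\qquad\E_{I\sim\eps}\|1_Z\D_I1_Z\|_2^2\ll p^{-13K}.
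\end{equation}

Now let $x$ be uniform on $F^n$ and $a_i$ uniform on $T_i^n$, all independently. Put $d:=a_1+a_2+a_3$, and let $\nu$ be the weight attached to the whole of $\Sym^2\langle X,A_1,A_2,A_3\rangle$. Define
\[ \Lambda_Z(f_0,f_1,f_2,f_3):=\E\,\nu\prod_{t=0}^3f_t(x+td). \]
On the support of $\nu$ all four points lie in $Z$. Adding a fixed linear combination of the $a_i$ to $x$ changes neither $\nu$ nor the joint law of the variables. Hence Lemma \ref{weights}, with $z'=x$, shows that
\begin{equation}\label{marginal}
\E\,\nu f(x+td)=\E_{y\in Z}f(y)+O(\err)
\end{equation}
for each $t$ and each $1$-bounded $f$.

The next proof uses the weighted Cauchy--Schwarz argument of \cite{gt-primes}.

\begin{lemma}[Relative generalized von Neumann]\label{rel-gvn}
If $|f_0|,\dots,|f_3|\leq1_Z$, then for each $t$ we have
\[ |\Lambda_Z(f_0,f_1,f_2,f_3)|^8\ll p^{7K}\|f_t\|_{3,\eps}^8+\err. \]
\end{lemma}

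\begin{proof}
Let $t_1,t_2,t_3$ be the other three indices, put $c_i:=t-t_i\neq0$, and replace $x$ by $x-\sum_it_ia_i$. The argument of $f_{t_i}$ is now independent of $a_i$, and the argument of $f_t$ is $x+\sum_ic_ia_i$.

The weight $\nu$ is a product of one factor for each quadratic monomial. For $i=1,2,3$ in turn, apply Cauchy--Schwarz to remove the copies of $f_{t_i}$ and to duplicate $a_i$. In doing so we weight the outer average by those factors which do not involve $a_i$. Their product has mean at most $2$, by Lemma \ref{weights}. The result is
\[ |\Lambda_Z(f_0,f_1,f_2,f_3)|^8\ll\E\,\nu_U\prod_{\omega\in\{0,1\}^3}f_t\Big(x+\sum_ic_ia_i^{\omega_i}\Big), \]
where $U$ is spanned by all quadratic monomials in $X$ and the $A_i^0,A_i^1$, except for the three products $A_i^0A_i^1$.

Change variables to $y:=x+\sum_ic_ia_i^0$, $h_i:=c_i(a_i^1-a_i^0)$ and $a_i^0$. The coefficient of $A_i^0A_i^1$ in $H_j^2$ is non-zero exactly when $i=j$. So $U$ meets the ten-dimensional space $\Sym^2\langle Y,H_1,H_2,H_3\rangle$ in dimension seven. It contains $U_\square$, and the intersection is therefore $U_\square$.

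We may apply Lemma \ref{weights} with $z'=(y,h_1,h_2,h_3)$. Indeed $y$ is uniform and independent of the three triples $(h_i,a_i^0,\widetilde a_i^0)$, which are independent of each other. In each coordinate, the support of the $i$th triple contains $\{0\}\times T_i\times T_i$ and a point with non-zero first entry. We may thus replace $\nu_U$ by $\nu_{U_\square}=p^{7K}\prod_\omega1_Z(y+\omega\cdot h)$, with error at most $\err$. Since $f_t$ is supported in $Z$, what remains is $p^{7K}\E\Delta_{h_1}\Delta_{h_2}\Delta_{h_3}f_t(y)$. Now apply Lemma \ref{compare}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rel-inc}]
Put $\eta:=c_1\delta^{32}$, where $c_1$ is a small constant. Put $\rho:=\eps\eta^2$ and $R':=\rho^2R/4$. If the exponent in $D$ is large enough, then $R'$ exceeds any prescribed constant multiple of $K+\log(2/\eta)$, and $\err\leq\eta$.

Call $J$ \emph{good} if $|J|\geq\rho n/2$ and the restriction of $Q$ to $F^J$ is $R'$-regular. By Lemma \ref{minors} and a union bound, a set $J\sim\rho$ fails to be good with probability at most
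\[ e^{-\rho n/8}+2p^Ke^{-R'/4}\leq\eta^8p^{-7K}. \]
For such $J$ put $g_J:=\sigma1_Z$.

If $J$ is good, then $Q$ is $R'$-regular on every coset $W$ of $F^J$. By Lemma \ref{weights}, applied in $W$, the set $Z\cap W$ is non-empty and $\|1_Z\|_{U^3(W)}^8\ll p^{-7K}$. Apply Theorem \ref{rel-inv} and Lemma \ref{kvn} on each coset. Using at most $\eta^{-O(1)}\leq D$ further polynomials per coset, we obtain a function $g_J$ with
\[ \|1_A-g_J\|_{U^3(J)}^8\ll\eta^8p^{-7K}. \]
If $g_J$ exceeds $8\sigma/7$ somewhere, for some good $J$, then the corresponding joint level set is the zero set we want.

Suppose that this never happens, and put $g:=\E_{J\sim\rho}g_J$. Then $0\leq g\leq\min(1,8\sigma/7)1_Z$, and $g$ has mean $\sigma$ on $Z$. By Lemma \ref{averaging} and \eqref{cubes},
\[ \|1_A-g\|_{3,\eps}^8\ll\eta p^{-7K/8}p^{-49K/8}+\eta p^{-K/2}p^{-13K/2}\ll\eta p^{-7K}. \]
Lemma \ref{rel-gvn} and telescoping now give
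\begin{equation}\label{close}
|\Lambda_Z(1_A,1_A,1_A,1_A)-\Lambda_Z(g,g,g,g)|\ll\eta^{1/8}=c_1^{1/8}\delta^4.
\end{equation}
The function $u:=1-7g/8\sigma$ takes values in $[0,1]$ and has mean $1/8$ on $Z$. From the inequality $\prod_t(1-u_t)\geq1-\sum_tu_t$ and \eqref{marginal}, we obtain
\[ \Lambda_Z(g,g,g,g)\geq(8\sigma/7)^4\big(\tfrac12-O(\err)\big)\geq\delta^4/2. \]
On the other hand $A$ is progression-free, so only $d=0$ contributes to its count. Since $\nu\leq p^{10K}$ and $n\geq R$, we have
\[ \Lambda_Z(1_A,1_A,1_A,1_A)\leq p^{10K}2^{-n}\leq\delta^4/4. \]
These two estimates contradict \eqref{close} when $c_1$ is small enough.
\end{proof}

\begin{thebibliography}{99}

\bibitem{berg} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 337--349.

\bibitem{bklm} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: VI}, preprint (2024).

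\bibitem{bkm} A. Bhangale, S. Khot and D. Minzer, \emph{Effective bounds for restricted $3$-arithmetic progressions in $\mathbb{F}_p^n$}, Discrete Analysis 2024:16.

\bibitem{bfkls} A. Burgin, A. Fragkos, D. Kruzel, M. Lacey and A. Stokolosa, \emph{Reasonable bounds for restricted polynomial progressions in $\mathbb{F}_p^n$}, arXiv:2610.12831.

\bibitem{cfp} D. Conlon, J. Fox and H. T. Pham, \emph{A note on arithmetic progressions with restricted differences}, arXiv:2605.13628.

\bibitem{fk} H. Furstenberg and Y. Katznelson, \emph{A density version of the Hales--Jewett theorem}, J. Anal. Math. \textbf{57} (1991), 64--119.

\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{green} B. Green, \emph{100 open problems}, manuscript.

\bibitem{gt-primes} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. \textbf{167} (2008), 481--547.

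\bibitem{gt} B. Green and T. Tao, \emph{New bounds for Szemer\'edi's theorem, I: Progressions of length 4 in finite field geometries}, Proc. Lond. Math. Soc. \textbf{98} (2009), 365--392.

\bibitem{hhm} J. H\k{a}z\l a, T. Holenstein and E. Mossel, \emph{Product space models of correlation: between noise stability and additive combinatorics}, Discrete Analysis 2018:20.

\bibitem{hb} D. R. Heath-Brown, \emph{Integer sets containing no arithmetic progressions}, J. London Math. Soc. \textbf{35} (1987), 385--394.

\bibitem{lss} J. Leng, A. Sah and M. Sawhney, \emph{Improved bounds for Szemer\'edi's theorem}, arXiv:2402.17995.

\bibitem{mil} L. Mili\'cevi\'c, \emph{A quasipolynomial inverse theorem for the $U^k(\mathbb{F}_p^n)$ norm in the high characteristic}, arXiv:2609.33733.

\bibitem{polymath} D. H. J. Polymath, \emph{A new proof of the density Hales--Jewett theorem}, Ann. of Math. \textbf{175} (2012), 1283--1327.

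\bibitem{pren} S. Prendiville, \emph{An inverse theorem for the Gowers $U^3$-norm relative to quadratic level sets}, arXiv:2409.07962.

\bibitem{shelah} S. Shelah, \emph{HJ numbers revisited}, arXiv:2607.14732.

\bibitem{sz} E. Szemer\'edi, \emph{Integer sets containing no arithmetic progressions}, Acta Math. Hungar. \textbf{56} (1990), 155--158.

\bibitem{var} P. Varnavides, \emph{On certain sets of positive density}, J. London Math. Soc. \textbf{34} (1959), 358--360.

\end{thebibliography}

\end{document}
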